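\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}{\mathrm e}
\newcommand{\D}{\mathbb D}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\dive}{div}

\title[Beyond the harmonic mean]{Beyond the harmonic mean: sharp inequalities for Neumann and Aharonov--Bohm spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P15; Secondary 58J50, 81Q10}
\keywords{Neumann eigenvalues, Aharonov--Bohm potentials, Power means, Majorization, Mabuchi geodesics}

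\begin{document}

\begin{abstract}
We strengthen the harmonic-mean inequalities of Chen and Yang for simply connected surfaces with curvature bounded above. The geodesic disk maximizes a strictly larger power mean of $\mu_2$ and $\mu_3$: on the sphere the exponent $-1$ improves to $-3/4$ for every area, and to $-1/2$ from the hemisphere on. Up to the hemisphere, the disk also minimizes the sums of the first three and four reciprocal positive Neumann eigenvalues. For Aharonov--Bohm potentials, the centered disk minimizes the sum of the first $n$ reciprocal eigenvalues for every $n$, every nonintegral flux and every admissible area. We also prove, with no curvature hypothesis, that the round sphere minimizes every partial sum of reciprocal positive eigenvalues among genus-zero surfaces of given area. This extends Hersch's inequality from three eigenvalues to the whole spectrum.
\end{abstract}

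\maketitle

\section{Introduction}

Write $0=\mu_1(X)<\mu_2(X)\leq\cdots$ for the Laplace eigenvalues of a compact connected surface $X$, with the Neumann condition if $X$ has a boundary, and put
\[
 \cS_n(X)=\sum_{j=2}^n\frac1{\mu_j(X)}.
\]
Szeg\H{o}'s conformal method \cite{Sz} shows that the disk minimizes $\cS_3$ among simply connected planar domains of given area. Bandle \cite{Ba72} extended this to surfaces of area $M$ and curvature at most $K$ when $KM\leq2\pi$, and Langford--Laugesen \cite{LL} reached $KM\leq\frac{16}{17}4\pi$. In the full range $KM<4\pi$, the bound for $\mu_2$ is due to Provenzano--Savo \cite{PS} and the bound for $\cS_3$ to Chen--Yang \cite{CY}. Hu--Liu--Wu--Zou \cite{HLWZ} carried the latter over to Lipschitz surfaces. For Aharonov--Bohm potentials, Michetti--Provenzano--Savo \cite{MPS} compared the first eigenvalue with that of the centered disk, and Chen--Yang \cite{CY} compared the harmonic mean of the first two.

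These results involve at most two eigenvalues, and no mean larger than the harmonic one. This paper goes past both limits.

All metrics and boundaries are smooth. For $K\in\mathbb R$, let $\cM_K$ consist of the compact simply connected surfaces with nonempty boundary and Gaussian curvature at most $K$, and let $\overline{\cM}_K$ consist of the closed ones. If $\Omega\in\cM_K$ has area $M$ and $KM<4\pi$, then $\Omega^\star$ is the geodesic disk of constant curvature $K$ and area $M$, and $p^\star$ is its center. We set
\begin{equation}\label{eq:omega}
 \mu^\star=\mu_2(\Omega^\star)=\mu_3(\Omega^\star),\qquad
 \omega=\min\left\{\frac12,\ \frac{4\pi^2}{\mu^\star|\partial\Omega^\star|^2}\right\}.
\end{equation}

\subsection{Main results}

The first theorem replaces the harmonic mean by a larger mean, for every area.

\begin{theorem}\label{thm:A}
Let $\Omega\in\cM_K$ have area $M$, with $KM<4\pi$. Then
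\begin{equation}\label{eq:A}
 \frac{1-\omega}2\left(\frac1{\mu_2(\Omega)}+\frac1{\mu_3(\Omega)}\right)
 +\frac{\omega}{\sqrt{\mu_2(\Omega)\mu_3(\Omega)}}\geq\frac1{\mu^\star},
\end{equation}
and consequently
\begin{equation}\label{eq:power}
 \mu_2(\Omega)^{-q}+\mu_3(\Omega)^{-q}\geq2(\mu^\star)^{-q}
 \qquad\text{for every }q\geq1-\omega.
\end{equation}
In each inequality, equality holds exactly when $\Omega$ is isometric to $\Omega^\star$. Moreover,
\begin{equation}\label{eq:omega-bound}
 \omega\geq\frac{\pi}{\max\{2\pi,\,4\pi-KM\}}.
\end{equation}
\end{theorem}

The inequality of \cite[Theorem~1.1]{CY} is the case $q=1$. By \eqref{eq:omega-bound}, one may take $q=3/4$ for every smooth simply connected proper domain of $\Sph$, and $q=1/2$ if its area is at least $2\pi$. For simply connected planar domains one may take $q=1-(j'_{1,1})^{-2}\approx0.705$.

Up to the hemisphere we can also lengthen the sum.

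\begin{theorem}\label{thm:B}
Let $\Omega\in\cM_K$ satisfy $K|\Omega|\leq2\pi$, and let $n\in\{4,5\}$. Then $\cS_n(\Omega)\geq\cS_n(\Omega^\star)$, with equality exactly when $\Omega$ is isometric to $\Omega^\star$.
\end{theorem}

At the endpoint $KM=4\pi$ the model is the whole sphere, and \cite[Corollary~3.2]{CY} compares $\cS_3$. Here we obtain every $n$, assuming neither a curvature bound nor simple connectivity.

\begin{theorem}\label{thm:C}
Let $X$ be a compact connected orientable surface of genus zero, with or without boundary. For every $n\geq2$,
\begin{equation}\label{eq:C}
 \cS_n(X)\geq\frac{|X|}{4\pi}\,\cS_n(\Sph),
\end{equation}
where $\Sph$ is the unit sphere. Round spheres give equality.
\end{theorem}

For closed $X$, the case $n=4$ is Hersch's inequality \cite{He70}.

For the magnetic problem, let $A_p^{(\nu)}$ be a closed real one-form on $\Omega\setminus\{p\}$ with integral $2\pi\nu$ around the interior point $p$. On a closed surface, $A_{z_1,z_2}^{(\nu)}$ has two poles, of fluxes $\nu$ and $-\nu$. The eigenvalues $0<\lambda_1\leq\lambda_2\leq\cdots$ are those of the form $\int|du-\ii uA|^2\,dv$ on all $L^2$ functions of finite energy.

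\begin{theorem}\label{thm:D}
Let $0<\nu\leq1/2$ and $n\geq1$.
\begin{enumerate}
\item[(i)] If $\Omega\in\cM_K$, $K|\Omega|<4\pi$, and $p$ is an interior point, then
\[
 \sum_{j=1}^n\frac1{\lambda_j(\Omega,A_p^{(\nu)})}\geq
 \sum_{j=1}^n\frac1{\lambda_j(\Omega^\star,A_{p^\star}^{(\nu)})},
\]
with equality exactly when $(\Omega,p)$ is isometric to $(\Omega^\star,p^\star)$.
\item[(ii)] Let $K>0$. Suppose that either $X\in\cM_K$, $K|X|\geq4\pi$ and $A=A_p^{(\nu)}$, or $X\in\overline{\cM}_K$ and $A=A_{z_1,z_2}^{(\nu)}$. Then
\[
 \sum_{j=1}^n\frac1{\lambda_j(X,A)}\geq
 \sum_{j=1}^n\frac1{\lambda_j(\Sph_K,A_{p^\star,-p^\star}^{(\nu)})},
\]
where $\Sph_K$ is the sphere of curvature $K$. Equality holds exactly when $X$ is isometric to $\Sph_K$ and the poles are antipodal.
\end{enumerate}
\end{theorem}

The inequalities of \cite[Theorems~1.2 and~1.4]{CY} are the case $n=2$. Theorems~\ref{thm:C} and~\ref{thm:D} are weak majorization statements. They therefore remain true when an increasing convex function is applied to each reciprocal eigenvalue \cite[Chapter~4]{MOA}. In particular, in each of these classes the model minimizes the spectral zeta function at every real argument greater than one.

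\begin{remark}
The natural complete statement for the Neumann problem is $\cS_n(\Omega)\geq\cS_n(\Omega^\star)$ for all $n$ and all $KM<4\pi$. We do not prove it: Theorem~\ref{thm:C} is its endpoint case and Theorem~\ref{thm:D} is its magnetic analogue. We also do not claim that the exponent in \eqref{eq:power} is optimal, and we do not classify the equality cases of \eqref{eq:C}.
\end{remark}

\subsection{Method and relation to previous work}

We use the Green-level coordinates of \cite{Ba72,PS,MPS}, Szeg\H{o}'s centering argument, and Hersch's variational principle for reciprocal sums \cite{He61}.

For Theorem~\ref{thm:A} we transplant the logarithmic derivative of the model profile according to area, in the spirit of Bossel's work on the Robin problem \cite{Bo}. This gives an exact formula for the energy saved by the isoperimetric deficit. The same deficit controls the determinant of the mass matrix, of which \cite{CY} uses only the trace. For Theorem~\ref{thm:B} we add trial functions pulled back by a Blaschke product of degree two. Pulling back by branched covers is an idea used by Yang--Yau \cite{YY}.

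Theorem~\ref{thm:C} rests on a convexity property of $\cS_n$ along Mabuchi geodesics \cite{Ma}. Deducing minimality from such convexity is a standard strategy in K\"ahler geometry, and we rely on the approximate geodesics of Chen \cite{Ch} and Chen--He \cite{CH}. For Theorem~\ref{thm:D} we use the energy orthogonality of angular sectors, as \cite{CY} does for two ground states. In each sector the model Green kernel turns out to be a Schur multiple of the actual one, so the majorization argument of Bapat--Sunder \cite{BS} applies. No ordering of the magnetic model spectrum is needed.

Sharp reciprocal sums of arbitrary length are known for the Dirichlet problem with fixed conformal radius \cite{PoS,LM} and for the Steklov problem \cite{HPS}; see \cite{Di} for related sums. On the sphere, Morpurgo \cite{Mo} treated the regularized sum of all reciprocals, and Wang--Zeng \cite{WZ} obtained remainder terms in Hersch's inequality. Stability of the Euclidean reciprocal-sum inequality is studied by Li--Wang \cite{LW}.

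Section~\ref{sec:prelim} fixes the coordinates and the variational principle. Sections~\ref{sec:A}--\ref{sec:D} prove the four theorems in order, and the appendix identifies the low Neumann spectrum of the model.

\section{Spectral preliminaries and Green-level reductions}\label{sec:prelim}

\subsection{Green-level coordinates}

Put $G^\star(a)=a(4\pi-Ka)$. Bol's isoperimetric inequality \cite{Ba80,CF} states that
\begin{equation}\label{eq:Bol}
 |\partial U|^2\geq G^\star(|U|)\qquad\text{for }U\in\cM_K,
\end{equation}
with equality only for geodesic disks of constant curvature $K$.

Let $\Omega\in\cM_K$ have area $M$, and choose a conformal diffeomorphism $w:\Omega\to\overline\D$ with $w(p)=0$. Write $w=\e^{t+\ii\theta}$, so that $-t/2\pi$ is the Green function with pole $p$ and the metric is $\rho(t,\theta)(dt^2+d\theta^2)$. Let $a(t)$ and $\ell(t)$ be the area and perimeter of $\{|w|\leq\e^t\}$, and define $G$ by
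\[
 G(a(t))=2\pi a'(t)=2\pi\int_0^{2\pi}\rho\,d\theta.
\]
The function $G$ is continuous and positive on $(0,M]$. Since $\ell=\int\sqrt\rho\,d\theta$, \eqref{eq:Bol} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:G}
 G^\star\leq\ell^2\leq G.
\end{equation}
If $G\equiv G^\star$, then $\rho$ is independent of $\theta$ and the metric is $da^2/G^\star+G^\star d\theta^2/4\pi^2$. Thus \emph{$G\equiv G^\star$ holds only for the centered model}.

Let $t(a)$ be the inverse of $a(t)$. When $KM<4\pi$, let $\tau(a)$ be the corresponding function for $(\Omega^\star,p^\star)$. Both vanish at $M$, so
\begin{equation}\label{eq:tau}
 t'=\frac{2\pi}G\leq\frac{2\pi}{G^\star}=\tau',\qquad \tau\leq t\leq0.
\end{equation}

For a closed surface we take $w$ onto the Riemann sphere, with $w(z_1)=0$ and $w(z_2)=\infty$. Then $t$ ranges over $\mathbb R$, $G$ is continuous and positive on $(0,M)$, and \eqref{eq:G} holds. Now $G\equiv G^\star$ characterizes $\Sph_K$ with antipodal poles.

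\subsection{The variational principle}

The following is a direct consequence of the min--max principle.

\begin{lemma}\label{lem:Ritz}
Let $\phi_1,\dots,\phi_k$ be orthonormal for the energy form, and of mean zero in the nonmagnetic case. Let $x_1\geq\dots\geq x_k$ be the eigenvalues of the mass matrix $\bigl(\int\phi_i\overline{\phi_j}\,dv\bigr)$. Then $1/\mu_{j+1}\geq x_j$, respectively $1/\lambda_j\geq x_j$, for $j\leq k$. In particular, these $k$ reciprocals have sum at least $\sum_j\int|\phi_j|^2\,dv$.
\end{lemma}

\subsection{The model disk}

The metric of $\Omega^\star$ is $dr^2+J(r)^2d\theta^2$ for $0\leq r\leq R$, where $J_{rr}=-KJ$, $J(0)=0$ and $J_r(0)=1$. We have $d\tau=dr/J$, $G^\star=4\pi^2J^2$, and $J_r(R)=1-KM/2\pi$.

Let $\eta_{m,0}<\eta_{m,1}<\cdots$ be the Neumann eigenvalues of angular order $m$. For $m\geq1$, let $v_m(\tau)>0$ be the radial profile belonging to $\eta_{m,0}$, normalized by $\int_0^Mv_m(\tau(a))^2da=1$. Then
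\begin{equation}\label{eq:vm}
 v_m''=(m^2-\eta_{m,0}J^2)v_m,\qquad v_m'(0)=0.
\end{equation}
As $\tau\to-\infty$, we have $v_m\sim v_m'/m\sim c\,\e^{m\tau}$ and $J\sim\tilde c\,\e^\tau$ for positive constants $c,\tilde c$. The appendix proves the following.

\begin{lemma}\label{lem:order}
One has $\mu_2(\Omega^\star)=\mu_3(\Omega^\star)=\eta_{1,0}$. If $KM\leq2\pi$, then $\mu_4(\Omega^\star)=\mu_5(\Omega^\star)=\eta_{2,0}$, and $v_1,v_2$ are strictly increasing.
\end{lemma}

\section{Proof of Theorem \ref{thm:A}}\label{sec:A}

\subsection{The logarithmic derivative of the model profile}

For $\tau\leq0$ set
\[
 y=\frac{v_1'}{v_1},\qquad W=\frac{1-y^2}{\mu^\star J^2}.
\]
By \eqref{eq:vm},
\begin{equation}\label{eq:Riccati}
 y'=1-y^2-\mu^\star J^2=-\mu^\star J^2(1-W),\qquad y(0)=0.
\end{equation}

\begin{lemma}\label{lem:W}
One has $|y|<1$ and $W\geq\omega$ on $(-\infty,0]$.
\end{lemma}

\begin{proof}
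Integrating $(v_1^2-v_1'^2)'=2\mu^\star J^2v_1v_1'$ from $-\infty$ shows that $W\to1/2$ as $\tau\to-\infty$. Hence $|y|<1$ near $-\infty$. By \eqref{eq:Riccati}, $y'<0$ wherever $|y|\geq1$. So $y$ cannot reach $1$, and if it reached $-1$ it could not return to $y(0)=0$. Thus $|y|<1$ and $W>0$.

We have $W(0)=4\pi^2/(\mu^\star|\partial\Omega^\star|^2)$. It therefore suffices to exclude an interior minimum with $W<1/2$. Put $\chi=J_r$, so that $(J^2)'=2\chi J^2$, $\chi'=-KJ^2$ and $\chi^2=1-KJ^2$. Then
\[
 W'=2y(1-W)-2\chi W.
\]
At a critical point with $0<W<1/2$ this gives $y^2\leq\chi^2$, that is, $K\leq\mu^\star W$. At such a point
\[
 W''=-2\mu^\star J^2(1-W)^2+2KJ^2W
 \leq2\mu^\star J^2\bigl(W^2-(1-W)^2\bigr)<0,
\]
so it is not a minimum.
\end{proof}

\subsection{Transplantation and centering}

From now on regard $y$ and $W$ as functions of area, through $\tau=\tau(a)$. Equation \eqref{eq:Riccati} becomes $dy/da=-\mu^\star(1-W)/2\pi$. Given a pole $p$, define
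\[
 f(t)=f_p(t)=\exp\left(-\int_t^0y(a(s))\,ds\right).
\]
Then $f'=yf$ and $\e^t\leq f\leq\e^{-t}$. Since $y\to1$ at the pole, $f$ decays exponentially as $t\to-\infty$, and $f\e^{\ii\theta}\in H^1(\Omega)$. Its energy is $E=2\pi\int(1+y^2)f^2dt$. The function $yf^2$ vanishes at both ends, and
\[
 \frac d{dt}(yf^2)=2y^2f^2-\frac{\mu^\star}{2\pi}(1-W)f^2a'(t).
\]
Using also $1-y^2=\mu^\star WG^\star/4\pi^2$ and $dt=2\pi\,da/G$, we obtain
\begin{equation}\label{eq:E}
 E=\mu^\star\int_0^M\left(1-W+W\frac{G^\star}G\right)f^2da
 \leq\mu^\star\int_0^M\left(1-\omega+\omega\frac{G^\star}G\right)f^2da.
\end{equation}
The inequality follows from \eqref{eq:G} and Lemma~\ref{lem:W}.

\begin{lemma}\label{lem:center}
For some interior point $p$, the function $f_p\e^{\ii\theta}$ has mean zero.
\end{lemma}

\begin{proof}
Identify $\Omega$ conformally with $\overline\D$, take $w_p=(z-p)/(1-\bar pz)$, and set
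\[
 V(p)=\int_\Omega f_p(\log|w_p|)\frac{w_p}{|w_p|}\,dv.
\]
The integrands are bounded by $1/|w_p|\leq2/|z-p|$, so they are uniformly integrable. They depend continuously on $p\neq z$, because $a(t)$ depends continuously on $p$ and $y$ is bounded and continuous. If $p\to\zeta\in\partial\D$, then $w_p\to-\zeta$ pointwise in $\D$, and $f_p(\log|w_p|)\to1$ because it lies between $|w_p|$ and $1/|w_p|$. Thus $V$ extends continuously to $\overline\D$ with $V(\zeta)=-M\zeta$ on $\partial\D$. By Brouwer's theorem it has an interior zero.
\end{proof}

\subsection{The determinant of the mass matrix}

On each level line put $c=\int\rho\,\e^{2\ii\theta}d\theta\big/\int\rho\,d\theta$. Note that $|c|<1$.

\begin{lemma}\label{lem:c}
On every level line, $\ell^2/G\leq\sqrt{1-|c|^2}$.
\end{lemma}

\begin{proof}
Let $k(\theta)=1-\operatorname{Re}(\bar c\,\e^{2\ii\theta})>0$. By Cauchy--Schwarz,
\[
 \ell^2\leq\int_0^{2\pi}\rho k\,d\theta\int_0^{2\pi}\frac{d\theta}k
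 =\frac{G}{2\pi}(1-|c|^2)\cdot\frac{2\pi}{\sqrt{1-|c|^2}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $p$ by Lemma~\ref{lem:center}. The functions $\sqrt{2/E}\,f\cos\theta$ and $\sqrt{2/E}\,f\sin\theta$ have mean zero and are orthonormal for the energy. Their mass matrix has eigenvalues
\[
 x_{1,2}=\frac{N\pm|Z|}E,\qquad N=\int_0^Mf^2da,\qquad Z=\int_0^Mcf^2da.
\]
Jensen's inequality for the concave function $\sqrt{1-|c|^2}$, Lemma~\ref{lem:c} and \eqref{eq:G} give
\begin{equation}\label{eq:det}
 E\sqrt{x_1x_2}=\sqrt{N^2-|Z|^2}
 \geq\int_0^M\frac{\ell^2}Gf^2da\geq\int_0^M\frac{G^\star}Gf^2da.
\end{equation}
Together with \eqref{eq:E}, this yields
\[
 (1-\omega)\frac{x_1+x_2}2+\omega\sqrt{x_1x_2}\geq\frac1{\mu^\star}.
\]
The left side increases in $x_1$ and $x_2$, so Lemma~\ref{lem:Ritz} proves \eqref{eq:A}. Equality forces equality in \eqref{eq:det}, hence $\ell^2\equiv G^\star$. At $a=M$ this is equality in \eqref{eq:Bol}, so $\Omega$ is isometric to $\Omega^\star$. The converse is clear.

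By monotonicity of power means, it suffices to prove \eqref{eq:power} for $q=1-\omega\in[1/2,1)$. Write $\mu_3/\mu_2=\e^{2u}$ with $u\geq0$. Then \eqref{eq:power} and its equality case follow from \eqref{eq:A} and
\[
 q\cosh u+1-q\leq(\cosh qu)^{1/q}.
\]
The two sides agree at $u=0$. With $z=\e^{-2qu}$, concavity of $\xi^{1/q-1}$ gives
\[
 \frac d{du}(\cosh qu)^{1/q}
 =\frac{\e^u}2(1-z)\left(\frac{1+z}2\right)^{1/q-1}
 \geq\frac{\e^u}2\int_z^1\xi^{1/q-1}d\xi=q\sinh u,
\]
as required.

It remains to prove \eqref{eq:omega-bound}. If $KM\leq2\pi$, apply \eqref{eq:A} to the surface $\Omega^\star$ with the curvature bound $2\pi/M$. The model is then a hemisphere, so $\mu^\star\leq4\pi/M$. Since $|\partial\Omega^\star|^2=M(4\pi-KM)$, we get $\omega\geq\pi/(4\pi-KM)$. If $KM\geq2\pi$, the function $\phi=J\cos\theta$ has mean zero, solves the eigenvalue equation with eigenvalue $2K$, and satisfies $\phi\,\partial_r\phi\leq0$ on $\partial\Omega^\star$. Hence $\mu^\star\leq2K$. Since $|\partial\Omega^\star|^2\leq4\pi^2/K$, we get $\omega=1/2$.
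\end{proof}

\section{Proof of Theorem \ref{thm:B}}\label{sec:B}

Assume $KM\leq2\pi$. For $m=1,2$, define a Lipschitz function on $\overline\D$ by
\[
 V_m(\zeta)=v_m\left(\frac{\log|\zeta|}m\right)\frac\zeta{|\zeta|},\qquad V_m(0)=0.
\]

\begin{lemma}\label{lem:Blaschke}
Let $B:\Omega\to\overline\D$ be a Blaschke product of degree $m$ in a conformal coordinate $w:\Omega\to\overline\D$. The real and imaginary parts of $V_m\circ B$ are orthogonal for the energy, each has energy $\eta_{m,0}/2$, and
\[
 \int_\Omega|V_m\circ B|^2dv\geq1.
\]
For $m=1$, equality implies that $\Omega$ is isometric to $\Omega^\star$.
\end{lemma}

\begin{proof}
Composition with $B$ multiplies the bilinear Dirichlet form by $m$. The energies can therefore be computed with $B=w^m$, for which $V_m\circ B=v_m(t)\e^{\ii m\theta}$. This proves the assertions on the energy.

Put $\psi=\frac1m\log|B|$ and $\alpha(t)=|\{\psi<t\}|$. The function $\alpha$ is continuous, and smooth away from the finitely many critical values of $\psi$. For a regular value $t$, the components of $\{\psi<t\}$ are simply connected by the maximum principle. Since $\sqrt{G^\star(a)}/a$ decreases, $\sqrt{G^\star}$ is subadditive. Applying \eqref{eq:Bol} to each component gives
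\[
 G^\star(\alpha(t))\leq|\{\psi=t\}|^2
 \leq\int_{\{\psi=t\}}|d\psi|\,ds\int_{\{\psi=t\}}\frac{ds}{|d\psi|}
 =2\pi\alpha'(t),
\]
where we used the argument principle and the coarea formula. Thus $(\tau\circ\alpha)'\geq1$. Since $\tau(\alpha(0))=0$, it follows that $\tau(\alpha(t))\leq t$. As $v_m$ is strictly increasing,
\[
 \int_\Omega|V_m\circ B|^2dv=\int_{-\infty}^0v_m(t)^2\,d\alpha(t)
 \geq\int_0^Mv_m(\tau(a))^2da=1.
\]
For $m=1$, equality gives $t\equiv\tau$ in the coordinate $B$, and so $G\equiv G^\star$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $B$ have degree $m$. By dominated convergence, the map
\[
 b\longmapsto\int_\Omega V_m\left(\frac{B-b}{1-\bar bB}\right)dv
\]
is continuous on $\overline\D$ and equals $-Mv_m(0)b$ on $\partial\D$. It therefore vanishes somewhere in $\D$. Using this with $m=1$, choose the coordinate $w$ so that $\Phi_1=V_1(w)$ has mean zero. Using it with $B=w^2$, choose $b$ so that
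\[
 \Phi_2=V_2\left(\frac{w^2-b}{1-\bar bw^2}\right)
\]
has mean zero.

The conformal involution $w\mapsto-w$ preserves the energy. Under it $\Phi_1$ is odd and $\Phi_2$ is even. Hence the four real and imaginary parts are mutually orthogonal for the energy. Lemmas~\ref{lem:Ritz}, \ref{lem:order} and~\ref{lem:Blaschke} give
\[
 \cS_5(\Omega)\geq\sum_{m=1}^2\frac2{\eta_{m,0}}\int_\Omega|\Phi_m|^2dv
 \geq\frac2{\eta_{1,0}}+\frac2{\eta_{2,0}}=\cS_5(\Omega^\star),
\]
with equality only for the model. Using $\Phi_1$ alone gives $\cS_3(\Omega)\geq\cS_3(\Omega^\star)$. Finally, $2\cS_4\geq\cS_3+\cS_5$ on every surface, with equality on $\Omega^\star$. This settles $n=4$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

In this section gradients and integrals refer to the unit round metric $g_0$, and $\Delta=\dive\nabla$. For a smooth positive function $\rho$ on $\Sph$, write $\mu_j(\rho)$ and $\cS_n(\rho)$ for the spectral data of $\rho g_0$. We use Korevaar's bound \cite{Ko}
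\begin{equation}\label{eq:Korevaar}
 \mu_j(\rho)\int\rho\leq C_1j,
\end{equation}
with an absolute constant $C_1$, and the following existence theorem.

\begin{proposition}[{\cite{Ch}; \cite[Theorems~1.1 and~1.4]{CH}}]\label{prop:geodesic}
Let $\varphi_1\in C^\infty(\Sph)$ satisfy $1+\Delta\varphi_1>0$. There is a constant $C_0$ such that, for every $\varepsilon\in(0,1]$, some $\varphi\in C^\infty([0,1]\times\Sph)$ satisfies $\varphi(0,\cdot)=0$, $\varphi(1,\cdot)=\varphi_1$, and
\begin{equation}\label{eq:geodesic}
 0<\rho:=1+\Delta\varphi\leq C_0,\qquad
 \rho\,\ddot\varphi=|\nabla\dot\varphi|^2+\varepsilon.
\end{equation}
Dots denote derivatives in $s\in[0,1]$.
\end{proposition}

\subsection{Convexity of reciprocal sums}

For $u$ with $\int u=0$, put $\|u\|_{-1}^2=\int u\,(-\Delta)^{-1}u$. Let $H_\rho$ be the space of $h\in L^2(\rho)$ with $\int\rho h=0$. An orthonormal basis $h_2,h_3,\dots$ of $H_\rho$ consisting of eigenfunctions of $\rho g_0$ diagonalizes the form $\|\rho h\|_{-1}^2$, with eigenvalues $x_j=1/\mu_j(\rho)$. By Ky Fan's principle,
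\begin{equation}\label{eq:KyFan}
 \cS_n(\rho)=\max\Bigl\{\sum_{j=2}^n\|\rho u_j\|_{-1}^2:
 u_2,\dots,u_n\text{ orthonormal in }H_\rho\Bigr\}.
\end{equation}

\begin{proposition}\label{prop:convex}
Let $F(s)=\cS_n(\rho(s,\cdot))$ along the path of Proposition~\ref{prop:geodesic}.
\begin{enumerate}
\item[(i)] $F(s)+C\varepsilon s^2$ is convex on $[0,1]$, where $C$ depends only on $n$ and $C_0$.
\item[(ii)] If $n$ is a perfect square, then $\liminf_{s\downarrow0}(F(s)-F(0))/s\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\psi=\dot\varphi$ and fix $s_0\in[0,1]$. Take the eigenfunctions $h_j$ at $s_0$ and extend them to all $s$ by the transport equation
\[
 \rho\,\dot h=\nabla\psi\cdot\nabla h.
\]
Since $\dot\rho=\Delta\psi$, every solution satisfies $\partial_s(\rho h)=\dive(h\nabla\psi)$. Products of solutions are solutions, so $\int\rho h_j$ and $\int\rho h_jh_k$ do not depend on $s$. Set $I_j(s)=\|\rho h_j\|_{-1}^2$ and $I=\sum_{j=2}^nI_j$. By \eqref{eq:KyFan}, the smooth function $I$ satisfies
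\begin{equation}\label{eq:support}
 I\leq F,\qquad I(s_0)=F(s_0).
\end{equation}

All derivatives below are evaluated at $s_0$. There $-x_j\Delta h_j=\rho h_j$, so $(-\Delta)^{-1}(\rho h_j)$ differs from $x_jh_j$ by a constant. Therefore
\[
 I'=2\sum_{j=2}^nx_j\int h_j\dive(h_j\nabla\psi)
 =-\int\nabla\psi\cdot\nabla\sum_{j=2}^nx_jh_j^2.
\]
If $s_0=0$ and $n$ is a square, the sum runs over complete spaces of spherical harmonics, so it is constant on $\Sph$. Then $I'(0)=0$, and \eqref{eq:support} proves (ii).

For the second derivative, abbreviate $h=h_j$ and $x=x_j$. We have
\begin{align*}
 \tfrac12I_j''
 &=\|\dive(h\nabla\psi)\|_{-1}^2
   -x\int\nabla h\cdot(\dot h\nabla\psi+h\nabla\ddot\varphi)\\
 &=\|\dive(h\nabla\psi)\|_{-1}^2
   -x\int\frac{(\nabla\psi\cdot\nabla h)^2}\rho
   +\int\ddot\varphi\,\bigl(x|\nabla h|^2-\rho h^2\bigr).
\end{align*}
Define $\{\psi,h\}$ by $d\psi\wedge dh=\{\psi,h\}\,dv_{g_0}$. Pointwise,
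\[
 |\nabla\psi|^2|\nabla h|^2-(\nabla\psi\cdot\nabla h)^2=\{\psi,h\}^2.
\]
The sphere carries no nonzero harmonic one-forms, so the Hodge decomposition of $h\,d\psi$ gives
\[
 \int h^2|\nabla\psi|^2=\|\dive(h\nabla\psi)\|_{-1}^2+\|\{\psi,h\}\|_{-1}^2.
\]
Substitute \eqref{eq:geodesic} for $\ddot\varphi$, apply these two identities, and drop the nonnegative term $\varepsilon x\int|\nabla h|^2/\rho$. The result is
\begin{equation}\label{eq:second}
 \tfrac12I_j''\geq x_j\int\frac{\{\psi,h_j\}^2}\rho
 -\|\{\psi,h_j\}\|_{-1}^2-\varepsilon\int h_j^2.
\end{equation}

By Stokes' theorem, $\{\psi,h_j\}/\rho$ lies in $H_\rho$, and its coefficients $b_{jk}=\int\{\psi,h_j\}h_k$ satisfy $b_{jk}=-b_{kj}$. The first two terms on the right of \eqref{eq:second} add up to $\sum_{k\geq2}(x_j-x_k)b_{jk}^2$. When we sum over $j\leq n$, the terms with $k\leq n$ cancel in pairs. Hence
\begin{equation}\label{eq:second-sum}
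 \tfrac12I''\geq\sum_{2\leq j\leq n<k}(x_j-x_k)b_{jk}^2-\varepsilon\sum_{j=2}^n\int h_j^2
 \geq-\varepsilon\sum_{j=2}^n\int h_j^2.
\end{equation}

Let $\bar h_j$ be the round average of $h_j$. The Poincar\'e inequality gives $\int(h_j-\bar h_j)^2\leq\mu_j(\rho)/2$. Since $4\pi\bar h_j=-\int\rho(h_j-\bar h_j)$ and $\int\rho^2\leq4\pi C_0$, we also have $4\pi\bar h_j^2\leq C_0\mu_j(\rho)/2$. By \eqref{eq:Korevaar}, the last sum in \eqref{eq:second-sum} is at most a constant $C=C(n,C_0)$.

Thus the continuous function $F(s)+C\varepsilon s^2$ is touched from below, at every $s_0$, by a smooth function whose second derivative at $s_0$ is nonnegative. After adding $\delta s^2$ with $\delta>0$ and any affine function, it has no interior local maximum. Letting $\delta\to0$ shows that it is convex.
\end{proof}

\subsection{Closed surfaces and surfaces with boundary}

\begin{proof}[Proof of Theorem \ref{thm:C}]
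First let $X$ be closed. By scaling and uniformization, its metric is $\rho_1g_0$ with $\int\rho_1=4\pi$, so we can write $\rho_1=1+\Delta\varphi_1$. If $n$ is a square, Proposition~\ref{prop:convex} gives $\cS_n(\rho_1)+C\varepsilon\geq\cS_n(\Sph)$. Letting $\varepsilon\to0$ proves \eqref{eq:C} for such $n$. It is trivial for $n=1$, with $\cS_1=0$. The sequence $n\mapsto\cS_n(X)$ is concave, while $n\mapsto\cS_n(\Sph)$ is affine between consecutive squares. This gives all $n$.

If $X$ has boundary, fill in the boundary circles with disks, extend the metric, and uniformize. Then $X\subset\Sph$ carries the metric $\rho g_0$, with $\rho$ smooth and positive on $\Sph$. Choose smooth positive $\rho_i$, equal to $\rho$ on $X$, with $\delta_i=\|\rho_i\|_{L^2(\Sph\setminus X)}\to0$. Let $u$ lie in the span of the first $j$ eigenfunctions of $\rho_ig_0$, and put $E=\int_{\Sph}|\nabla u|^2$ and $N=\int_X\rho u^2$. The Sobolev and Poincar\'e inequalities give $\|u\|_{L^4(\Sph)}^2\leq C'(E+N)$ with $C'$ independent of $i$. Hence
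\[
 E\leq\mu_j(\rho_i)\bigl(N+C'\delta_i(E+N)\bigr).
\]
The numbers $\mu_j(\rho_i)$ are bounded by \eqref{eq:Korevaar}, so $E\leq(\mu_j(\rho_i)+o(1))N$ uniformly in $u$. In particular, restriction to $X$ is injective on this span for large $i$. The min--max principle gives $\mu_j(X)\leq\mu_j(\rho_i)+o(1)$. Since $\int\rho_i\to|X|$, the closed case implies \eqref{eq:C}.
\end{proof}

\section{Reciprocal sums of Aharonov--Bohm eigenvalues}\label{sec:D}

For a compact nonnegative operator $T$, let $\sigma_j(T)$ be the sum of its $j$ largest eigenvalues, with $\sigma_0(T)=0$.

\subsection{Reduction to angular sectors}

By gauge invariance we may take $A=\nu\,d\theta$. The magnetic energy is then
\[
 \iint\bigl(|u_t|^2+|u_\theta-\ii\nu u|^2\bigr)\,dt\,d\theta.
\]
The sectors $f(t)\e^{\ii m\theta}$, $m\in\mathbb Z$, are orthogonal for this form. In the $m$th sector the energy is $2\pi\int(|f'|^2+s^2|f|^2)\,dt$ with $s=|m-\nu|>0$, and the squared norm is $\int|f|^2da$.

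Let $T_s$ be the integral operator on $L^2(0,M)$ with kernel
\begin{equation}\label{eq:kernel}
 k_s(a,b)=\frac1{4\pi s}\left(\e^{-s|t(a)-t(b)|}+\e^{s(t(a)+t(b))}\right),
\end{equation}
where the second term is omitted for a closed surface. This is the Green kernel of $2\pi(-\partial_t^2+s^2)$ on the half-line with the Neumann condition, respectively on the line. The first term is positive definite, because $\e^{-s|t|}$ has a positive Fourier transform. The second is nonnegative of rank one.

Let $h$ run through an orthonormal eigenbasis of $T_{|m-\nu|}$, with eigenvalues $x$, and let $m$ run through $\mathbb Z$. The functions $\sqrt x\,h(a(t))\e^{\ii m\theta}$ are orthonormal for the energy and have squared norm $x$. By Lemma~\ref{lem:Ritz},
\begin{equation}\label{eq:sectors}
 \sum_{j=1}^n\frac1{\lambda_j}\geq\sum_{m\in\mathbb Z}\sigma_{j_m}(T_{|m-\nu|})
 \qquad\text{whenever }j_m\geq0,\quad\sum_mj_m=n.
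\end{equation}
Write $T_s^\star$ and $k_s^\star$ for the operators and kernels of the model. There the variables separate, so \eqref{eq:sectors} is an equality for some choice of the $j_m$. It therefore suffices to compare $\sigma_j(T_s)$ with $\sigma_j(T_s^\star)$ for all $j\geq1$ and $s>0$.

\subsection{A Schur product comparison}

The inequality in the next lemma is an integral-operator form of the theorem of Bapat--Sunder \cite{BS}.

\begin{lemma}\label{lem:Schur}
Let $T$ be a positive definite operator on $L^2(0,M)$ with a bounded symmetric kernel $k>0$. Let $0<M'\leq M$, and let $\beta,\gamma$ be positive continuous functions on $(0,M')$ such that $\gamma$ is nondecreasing and $\beta^2\gamma\leq1$. Let $T^\star$ act on $L^2(0,M')$ with kernel
\[
 k(a,b)\,\beta(a)\beta(b)\,\gamma(\min\{a,b\}).
\]
Then $\sigma_j(T^\star)\leq\sigma_j(T)$ for every $j\geq1$, and the inequality is strict unless $\gamma$ is constant.
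\end{lemma}

\begin{proof}
The vectors $e_a=\beta(a)\mathbf 1_{(0,\gamma(a))}\in L^2(0,\infty)$ satisfy $\langle e_a,e_b\rangle=\beta(a)\beta(b)\gamma(\min\{a,b\})$. Let $\xi_i(a)$ be their coordinates in a real orthonormal basis, extended by zero for $a\geq M'$. Then $\sum_i\xi_i^2\leq1$, and $T^\star=\sum_i\xi_iT\xi_i$ as quadratic forms.

Let $u_1,\dots,u_j$ be orthonormal eigenfunctions for the $j$ largest eigenvalues of $T^\star$. Let $(h_l)$ be an orthonormal eigenbasis of $T$, with eigenvalues $x_1\geq x_2\geq\cdots>0$. Put $c_l=\sum_i\sum_{r\leq j}\langle\xi_iu_r,h_l\rangle^2$. Bessel's inequality and Parseval's identity give
\[
 c_l\leq\sum_i\|\xi_ih_l\|^2\leq1,\qquad
 \sum_lc_l=\sum_{i,r}\|\xi_iu_r\|^2\leq j.
\]
Therefore $\sigma_j(T^\star)=\sum_lc_lx_l\leq x_1+\dots+x_j$.

If equality holds, then $c_l=0$ whenever $x_l<x_j$. So all the functions $\xi_iu_1$ lie in the span of finitely many $h_l$. Since the kernel of $T^\star$ is positive, $u_1\neq0$ almost everywhere. It follows that the vectors $e_a$, for $a$ outside a null set, span a finite-dimensional space. Vectors $e_a$ with distinct values of $\gamma(a)$ are linearly independent. Hence $\gamma$ takes finitely many values on a dense set, and by continuity it is constant.
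\end{proof}

\subsection{Disks, large-area surfaces and closed surfaces}

\begin{proof}[Proof of Theorem \ref{thm:D}]
(i) For $a\leq b$, \eqref{eq:kernel} reads $k_s(a,b)=\e^{st(a)}\cosh(st(b))/(2\pi s)$. The same formula with $\tau$ gives $k_s^\star$. Thus $k_s^\star(a,b)=k_s(a,b)\beta(a)\beta(b)\gamma(a)$, where
\[
 \beta=\frac{\cosh s\tau}{\cosh st},\qquad
 \gamma=\frac{1+\e^{-2st}}{1+\e^{-2s\tau}}.
\]
By \eqref{eq:tau},
\[
 \beta^2\gamma=\frac{1+\e^{2s\tau}}{1+\e^{2st}}\leq1,\qquad
 (\log\gamma)'=2s\left(\frac{\tau'}{1+\e^{2s\tau}}-\frac{t'}{1+\e^{2st}}\right)\geq0.
\]
Lemma~\ref{lem:Schur} with $M'=M$, together with \eqref{eq:sectors}, proves the inequality. If equality holds, then $\gamma$ is constant for some $s$. Since $\gamma(M)=1$, this gives $t\equiv\tau$, so $G\equiv G^\star$ and $(\Omega,p)$ is the centered model.

(ii) Put $M'=4\pi/K$. Then $M=|X|\geq M'$, by hypothesis or by the Gauss--Bonnet theorem. On $(0,M')$ the model kernel is $\e^{-s|\tau(a)-\tau(b)|}/(4\pi s)$, where $\tau'=2\pi/G^\star$. Let $T_s^0\leq T_s$ be the operator given by the first term of \eqref{eq:kernel}. By \eqref{eq:G}, the function $\delta=\tau-t$ is nondecreasing on $(0,M')$. Hence
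\[
 \e^{-s|\tau(a)-\tau(b)|}=\e^{-s|t(a)-t(b)|}\,\e^{-s|\delta(a)-\delta(b)|}.
\]
Lemma~\ref{lem:Schur}, with $\beta=\e^{-s\delta}$ and $\gamma=\e^{2s\delta}$, gives $\sigma_j(T_s^\star)\leq\sigma_j(T_s^0)\leq\sigma_j(T_s)$. The inequality follows from \eqref{eq:sectors}.

If equality holds, then $\delta$ is constant, so $G=G^\star$ on $(0,M')$ and $G(a)\to0$ as $a\to M'$. This is possible only if $X$ is closed and $M=M'$. Then $G\equiv G^\star$, so $X$ is $\Sph_K$ with antipodal poles. The converses in (i) and (ii) are immediate.
\end{proof}

\appendix
\section{Ordering of the low spectrum of the model}

The first step below is the classical factorization also used in \cite{CY}. We apply it twice.

\begin{proof}[Proof of Lemma \ref{lem:order}]
The Neumann spectrum of $\Omega^\star$ consists of the $\eta_{0,j}$, counted once, and the $\eta_{m,j}$ with $m\geq1$, counted twice. By min--max, $\eta_{m,j}$ is nondecreasing in $m$. For the statements on eigenvalues it therefore suffices to show that $\eta_{1,0}\leq\eta_{0,1}$, and that $\eta_{2,0}\leq\eta_{0,1}$ when $KM\leq2\pi$.

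Put $\kappa=J_r/J$ and $L_m=-\partial_r^2-\kappa\partial_r+m^2J^{-2}$. From $\kappa_r=-J^{-2}$ and $\kappa^2=J^{-2}-K$ we get
\begin{align*}
 L_m-m(m+1)K&=-(\partial_r+(m+1)\kappa)(\partial_r-m\kappa),\\
 L_{m+1}-m(m+1)K&=-(\partial_r-m\kappa)(\partial_r+(m+1)\kappa).
\end{align*}
Let $u_0$ be the radial eigenfunction for $\eta=\eta_{0,1}$, and set $u_1=\partial_ru_0$ and $u_2=(\partial_r-\kappa)u_1$. Then $L_mu_m=\eta u_m$ for $m=1,2$. Since $u_0$ is smooth and even in $r$, we have $u_m=O(r^m)$, and $u_m$ has finite energy.

As $u_1(R)=0$, the Rayleigh quotient of $u_1$ equals $\eta$, so $\eta_{1,0}\leq\eta$. Uniqueness for the radial equation gives $u_2(R)=\partial_ru_1(R)\neq0$. Moreover $(\partial_r+2\kappa)u_2=(2K-\eta)u_1$, so $u_2\,\partial_ru_2=-2\kappa u_2^2$ at $R$. If $KM\leq2\pi$, then $\kappa(R)\geq0$, and integration by parts shows that the Rayleigh quotient of $u_2$ is at most $\eta$. Thus $\eta_{2,0}\leq\eta$.

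Finally, if $KM\leq2\pi$, then $J$ is strictly increasing on $[0,R]$. By \eqref{eq:vm}, $v_m''$ changes sign at most once, from positive to negative. Since $v_m'$ vanishes at $-\infty$ and at $0$, it is positive in between.
\end{proof}

\end{document}
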